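# Lagrangian spheres with one double point in $\mathbb R^4$ are smoothly unknotted and unlinked

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Lagrangian knot problem for immersed spheres in the standard symplectic $\mathbb R^4$. We prove that every disjoint union of Lagrangian spheres, each with exactly one transverse double point, is smoothly isotopic to a split union of standard Whitney spheres. The earlier classification of such spheres applies to a single sphere lying, homologically essentially, in the complement of a conic. We make no assumption on position, size or number of components. The proof degenerates complex lines in the complement of the link and extracts a circle of disjoint holomorphic planes, which encloses one component in a standard 4-ball. Our conclusion is smooth, and the corresponding Hamiltonian classification is not obtained here.

## 1. Introduction

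There is no embedded Lagrangian sphere in $(\mathbb R^4,\omega_0)$, so the simplest Lagrangian spheres there have one double point. We call the image of a Lagrangian immersion $S^2\to\mathbb R^4$ a *nodal sphere* if its only self-intersection is one transverse double point. A *Whitney link* is a finite disjoint union of nodal spheres. In this paper we classify Whitney links up to smooth isotopy.

We first fix the standard example. Identify $\mathbb R^4$ with $\mathbb C^2$, with coordinates $(z,w)$, and put
$$
\mu=\tfrac12(|z|^2-|w|^2),\qquad f=zw-1,\qquad W_0=\{\mu=0,\ |f|=1\}.
$$
The set $W_0$ consists of the points $(\gamma e^{i\vartheta},\gamma e^{-i\vartheta})$, where $\gamma$ runs over the lemniscate $|\gamma^2-1|=1$. It is a nodal sphere with double point at the origin, and we call it the *standard Whitney sphere*.

Our main result is the following.

**Theorem 1.1.** *Let $W=W_1\sqcup\dots\sqcup W_m\subset\mathbb R^4$ be a Whitney link. There is a compactly supported smooth isotopy of $\mathbb R^4$ carrying $W$ to a union of $m$ translated and rescaled copies of $W_0$ that lie in pairwise disjoint round balls.*

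The symplectic statement behind it is Theorem 3.8.

**Corollary 1.2.**

1. *The complement of an $m$-component Whitney link has free fundamental group of rank $m$.*
2. *If a Legendrian 2-sphere in the standard contact $\mathbb R^5$ has exactly one Reeb chord, and this chord is transverse, then its Lagrangian projection is smoothly isotopic to $W_0$.*
3. *If $\Sigma$ is a 2-knot with non-cyclic group, then $W_0\#\Sigma$ is not smoothly isotopic to a nodal sphere.*

One expects more, namely that every nodal sphere is Hamiltonian isotopic to a rescaling of $W_0$. We do not prove this. Remark 4.1 explains what is missing.

### 1.1 Historical context

The Lagrangian knot problem asks which smooth isotopy classes of surfaces have Lagrangian representatives [EP2]. In $\mathbb R^4$, Luttinger [Lu] excluded many knotted tori, and Eliashberg and Polterovich [EP1] proved that Lagrangian planes which are flat at infinity are unknotted. Dimitroglou Rizell, Goodman and Ivrii [DGI] then showed that any two Lagrangian tori in $\mathbb R^4$ are Lagrangian isotopic. Côté [Co] used their methods to prove unlinking results for tori. Recently, Adaloglou and Hauber [AH] gave a Hamiltonian classification of monotone tori in $\mathbb{CP}^2$.

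For nodal spheres, the closest result is due to Dimitroglou Rizell [DR]. He proved that a homologically essential nodal sphere in the complement of a conic and a transverse line in $\mathbb{CP}^2$ is Hamiltonian isotopic to a standard one. An arbitrary nodal sphere in $\mathbb R^4$ does not come with such a conic. Indeed, in $\mathbb{CP}^2$ there are nodal spheres that cannot be displaced from lines and conics [DET].

In higher dimensions, Ekholm and Smith studied the topology of exact Lagrangians with one double point [ES1], and found homotopical constraints on two-component Whitney sphere links [ES2]. To our knowledge, Theorem 1.1 is new even for $m=1$.

### 1.2 Outline of the proof

We follow the strategy that [DGI] introduced for tori: break complex lines, count indices, and assemble the resulting planes into a solid torus. Applying their theorem to a torus obtained by surgery on the double point is not enough, because the solid torus may meet the disc that undoes the surgery. Stretching the neck around the nodal sphere itself has a similar defect. Its neighbourhood contains holomorphic planes through the double point, and these can appear in the limit.

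We avoid both problems by working only in the complement of $W$. Section 2 shows that this complement has cylindrical ends with no contractible Reeb orbits. It also shows that a suitable solid torus encloses a component of $W$ in a standard ball.

In Section 3 we observe that the space of lines in the complement through a fixed point is not compact. As in Hofer's argument [Ho], this produces a finite energy plane. Two kinds of breaking can affect its deformations, and neither occurs for a single flat monotone torus. The plane can break along another component of the link, or along a non-trivial cylinder created by the monodromy around the double point. We exclude both by first minimising the area of the plane and then maximising the period of its asymptotic orbit. The theorem follows by induction in Section 4.

## 2. A neighbourhood of a nodal sphere

This section describes the contact boundary of a neighbourhood of a nodal sphere, and reduces the main theorem to finding a solid torus.

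### 2.1 The contact boundary

The normal Euler number of a Lagrangian sphere is $-2$, so the double point of a nodal sphere in $\mathbb R^4$ is positive. By Weinstein's theorem for immersions, every nodal sphere therefore has a neighbourhood symplectomorphic to a neighbourhood of $W_0$, by a map that matches the two spheres; see [DR].

The map
$$
G=(\mu,\log|f|):\mathbb C^2\setminus\{f=0\}\to\mathbb R^2
$$
is a Lagrangian torus fibration. Its only singular fibre is $W_0$, which has one focus-focus point [Au]. We use the following standard description of such a fibration [Sy, Ev].

* Near $W_0$ and away from it, there are action-angle coordinates $(p,\theta)$ with $\omega_0=dp\wedge d\theta$. They are defined up to a linear monodromy, and $p\to0$ at $W_0$.
* In the coordinates $p$, the base is a neighbourhood of the origin in a plane slit along a ray. The two banks are glued by a shear that fixes the ray.
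* Let $n$ be the class, in the first homology of a smooth fibre, of an orbit of the circle action generated by $\mu$. For a class $v$ in this group, let $\kappa(v)$ be the winding number of $f$ along $v$. Then $\ker\kappa=\mathbb Zn$, and the monodromy is $v\mapsto v\pm\kappa(v)n$.

Choose a small smooth closed curve $\Gamma$ around the singular value which, in the coordinates $p$, has positive curvature and is transverse to the radial direction. In the slit plane it appears as a convex curve with one corner on the slit, and the shear straightens this corner. Let $N$ be the preimage under $G$ of the disc bounded by $\Gamma$. Put $Y=\partial N$ and $\alpha=(p\cdot d\theta)|_Y$. The form $\alpha$ is globally defined because the monodromy is linear.

**Lemma 2.1.**

1. *The form $\alpha$ is a contact form, and $(N\setminus W_0,\omega_0)\cong((-\infty,0]\times Y,\,d(e^r\alpha))$.*
2. *The closed Reeb orbits form Morse–Bott circle families, each of which sweeps out a fibre of $Y\to\Gamma$. Only finitely many families have period below a given bound.*
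3. *No closed Reeb orbit is contractible in $Y$.*
4. *The class $n$ vanishes in $H_1(Y;\mathbb Z)$.*

*Proof.* The identification in (1) is $(r,p,\theta)\mapsto(e^rp,\theta)$.

Parametrise $\Gamma$ by $p(t)$ and let $\nu(t)$ be its outward conormal. The Reeb field is $\langle p,\nu\rangle^{-1}\,\nu\cdot\partial_\theta$. Closed orbits occur exactly where $\nu$ has rational direction. They are Morse–Bott because $\nu$ turns with non-zero speed. An orbit of class $v$ has period $\langle p,v\rangle$, which is at least a fixed positive multiple of $|v|$ in the slit chart. This proves (2).

The fibres of a torus bundle over a circle are $\pi_1$-injective, which gives (3). Finally, a class $v$ with $\kappa(v)=1$ is homologous in $Y$ to its image $v\pm n$ under the monodromy, which gives (4). ∎

The vector field $\partial_t$ is a nowhere vanishing section of $\ker\alpha$. Together with $\partial_r$, it defines a complex trivialisation $\tau$ of $T(\mathbb R\times Y)$.

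Now let $W=W_1\sqcup\dots\sqcup W_m$ be a Whitney link. Fix pairwise disjoint neighbourhoods $N_j$ of the $W_j$ of the above form, with boundaries $Y_j$. We may shrink them at any time by replacing the level $r=0$ with a lower one.

### 2.2 Areas and Chern numbers

If $u$ is a surface whose ends are asymptotic to Reeb orbits, we write $c(u)$ for its first Chern number relative to $\tau$.

**Lemma 2.2.** *For each $j$ there is a number $a_j$ with the following property. Let $u$ be a plane in $\mathbb R^4\setminus W$ of positive area with $c(u)=1$, negatively asymptotic to an orbit of class $v$ in $Y_j$. Then $\kappa(v)=\pm1$, the orbit is simple, and $u$ has area $a_j$.*

*Proof.* Comparing $\tau$ with the constant trivialisation of $T\mathbb C^2$ gives a class in $H^1(Y_j;\mathbb Z)$, whose value on $v$ is $c(u)$ up to a fixed sign. By Lemma 2.1(4) this class vanishes on $n$. Hence $c(u)=m_j\kappa(v)$ for an integer $m_j$ independent of $u$.

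Similarly, if $\lambda_0$ is a primitive of $\omega_0$ on $\mathbb R^4$, then $\lambda_0-e^r\alpha$ is closed on $N_j\setminus W_j$. Stokes' theorem shows that the area of $u$ is $b_j\kappa(v)$ for a real number $b_j$ independent of $u$.

If $c(u)=1$, then $\kappa(v)=\pm1$. So $v$ is primitive and the area is $a_j:=|b_j|$. ∎

### 2.3 Solid tori and 4-balls

We borrow the following name from [AH].

**Definition 2.3.** A *wall* for $W_j$ is a smoothly embedded solid torus $V\subset\mathbb R^4$ such that:

1. $V$ is disjoint from $N_i$ for $i\ne j$;
2. $V\cap N_j=\partial V$, and $V$ is transverse to $Y_j$;
3. $\partial V$ is isotopic in $Y_j$ to a fibre, by an isotopy taking the meridian of $V$ to a class $v$ with $\kappa(v)=\pm1$.

For small $\varepsilon>0$ put
$$
K=\{|\mu|\le\varepsilon,\ |f|\le1+\varepsilon\}\subset\mathbb C^2 .
$$
This is the preimage of a compact convex neighbourhood of the origin under the proper, homogeneous quadratic map $(\mu,zw):\mathbb C^2\to\mathbb R\times\mathbb C$. So $K$ is strictly star-shaped. After rounding corners, it is a 4-ball containing $W_0$ in its interior.

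**Lemma 2.4.** *If $W_j$ has a wall, there is an orientation-preserving embedding $\iota:K\to\mathbb R^4$ with $\iota(W_0)=W_j$, whose image is disjoint from the other components of $W$.*

*Proof.* Thicken the wall $V$ slightly, and put
$$
B=N_j\cup(V\times[-1,1]),
$$
where the two pieces meet in $\partial V\times[-1,1]\subset Y_j$. Then $B$ misses the other components.

A diffeomorphism of $\partial V$ that preserves the meridian slope extends over $V$. Therefore the oriented diffeomorphism type of $(B,W_j)$ depends only on the isotopy class in $Y_j$ of the torus $\partial V$ with its meridian slope.

There is only one such class for walls. Indeed, all fibres of $Y_j$ are isotopic, and moving a fibre once around the base replaces $v$ by $v\pm\kappa(v)n$. This operation acts transitively on the slopes with $\kappa(v)=\pm1$.

It remains to see that $(K,W_0)$ arises in the same way. The part of $K$ where $|f|\ge1-\varepsilon$ is the preimage under $G$ of a rectangle around the singular value, so it is $N$ with a collar attached. On the part where $|f|\le1-\varepsilon$ we have $zw\neq0$. This part is therefore a trivial circle bundle over
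$$
[-\varepsilon,\varepsilon]\times\{|f|\le1-\varepsilon\},
$$
that is, a thickened solid torus. It is attached along a neighbourhood of a fibre, and $f$ winds once along its meridian. Hence $(B,W_j)\cong(K,W_0)$ as oriented pairs. ∎

## 3. Holomorphic planes in the complement of a Whitney link

In this section we construct a wall for one of the components of $W$. After fixing the analytic setting, we prove a counting lemma for holomorphic buildings. We then use it twice: once to find a plane, and once to show that a family of planes is compact.

### 3.1 The setting

Choose $R>\max_j a_j$ so large that the open ball of capacity $R$ contains every $N_j$. Compactify this ball to $\mathbb{CP}^2$ by adding a line $L_\infty$ of area $R$, and put
$$
X=\mathbb{CP}^2\setminus W .
$$
By Lemma 2.1, $X$ has negative cylindrical ends modelled on $Y_1,\dots,Y_m$.

Choose a compatible almost complex structure $J$ on $X$ that is cylindrical on each $N_j\setminus W_j$, standard near $L_\infty$, and generic on the remaining open region. All curves below have genus zero and finite energy. We use the following results.

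**(A) Index and genericity** [Bo, We1, We2]. Near a torus of closed orbits, the linearised Reeb flow in the trivialisation $\tau$ is a shear of the same sign as for the unit cotangent bundle of a flat torus. The two non-degenerate perturbations of the asymptotic operator thus have Conley–Zehnder indices $0$ and $1$. At a negative puncture, the index $0$ corresponds to an orbit that is free to move in its family, and the index $1$ to a fixed orbit.

As in [DGI, §3], a curve $u$ in $X$ with $k$ punctures and free orbits has
$$
\operatorname{ind}(u)=2c(u)+k-2. \tag{3.1}
$$
By the maximum principle every punctured curve in $X$ leaves the ends, so it passes through the region where $J$ is generic. Simple punctured curves therefore form manifolds of dimension (3.1).

**(B) Compactness** [BEHWZ, Theorem 10.2]. A sequence of spheres, or of planes asymptotic to one orbit family, with bounded area has a subsequence converging to a stable holomorphic building. This building has a main level in $X$ and finitely many lower levels in the symplectisations $\mathbb R\times Y_j$. The areas of the main level components add up to the area of the curves in the sequence.

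**(C) Positivity of intersections** [McD, MW]. Two distinct simple curves meet in isolated points of positive index, and such intersections persist under perturbation. A simple curve that is locally a smooth limit of embedded curves is embedded.

**(D) Automatic transversality** [We1]. Let $u$ be an immersed punctured curve of genus zero, with each orbit either free or fixed. Define $c_N$ by
$$
2c_N=\operatorname{ind}(u)-2+\#\{\text{punctures of even Conley–Zehnder index}\},
$$
where the index takes the constraints into account. If $\operatorname{ind}(u)>c_N$, then $u$ is regular. A non-zero element of the kernel of the normal Cauchy–Riemann operator has at most $c_N$ zeros. In particular, this kernel is trivial if $c_N<0$.

We record two consequences of (A).

First, *every punctured curve in $X$ has non-negative index*. If $u$ is a $d$-fold cover of a simple curve $u'$, then $c(u)=d\,c(u')$. The Riemann–Hurwitz formula then gives $\operatorname{ind}(u)\ge d\operatorname{ind}(u')\ge0$.

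Second, consider the simple punctured curves that have intersection number one with $L_\infty$. The intersection point defines a smooth map from each of their countably many moduli spaces to $L_\infty$. By Sard's theorem we may fix a point $q\in L_\infty$ such that
$$
\text{every such curve through } q \text{ has index at least } 2. \tag{3.2}
$$

### 3.2 Analysis of limit buildings

For a component $v$ of a building, let $s(v)$ be the number of its punctures and nodal points. Define its *weight* by
$$
\operatorname{wt}(v)=2c(v)+s(v)-2 .
$$
We call a non-constant component *closed* if it has no punctures.

**Lemma 3.1.** *Consider a limit building as in (B), with no closed component.*

1. *The weights add up to the index of the curves in the sequence.*
2. *Every weight is non-negative. For a non-constant component $v$ of the main level, $\operatorname{wt}(v)\geq\operatorname{ind}(v)$.*
3. *If $s(v)=1$, then $v$ is a plane in the main level, and $\operatorname{wt}(v)=2c(v)-1$ is odd.*

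*Proof.* Both $c$ and the Euler characteristic $2-s(v)$ are additive under gluing, which proves (1).

For a non-constant component of the main level, the weight is the index plus the number of nodal points, so it is non-negative. A constant component has $c=0$ and, by stability, at least three nodal points.

A non-constant component of a lower level has $c=0$, because $\tau$ is defined on the whole symplectisation. It cannot have exactly one puncture, since it would then contract a Reeb orbit, contradicting Lemma 2.1(3). So it has $s\ge2$ and non-negative weight. This proves (2) and (3). ∎

Let $\mathcal P$ denote the set of unparametrised embedded $J$-holomorphic planes in $X\setminus L_\infty$ with $c=1$. Lemma 2.2 applies to each of them.

**Lemma 3.2.** *Let $v$ be a main level plane of weight one in a limit of embedded curves. If $v$ is disjoint from $L_\infty$, then $v\in\mathcal P$.*

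*Proof.* We have $c(v)=1$. Since $c$ is multiplicative under covers, $v$ is simple. It is then embedded by (C). ∎

### 3.3 Degenerating lines

**Proposition 3.3.** *The set $\mathcal P$ is non-empty.*

*Proof.* Let $\mathcal M$ be the space of $J$-holomorphic spheres in $X$ that pass through $q$ and have degree one in $\mathbb{CP}^2$. It contains $L_\infty$.

By the adjunction formula these spheres are embedded, with normal bundle of degree one. By automatic transversality for closed curves [HLS], $\mathcal M$ is a surface, and each of its non-zero tangent vectors is a normal section vanishing only at $q$. Hence the spheres of $\mathcal M$ cover an open subset of the connected manifold $X\setminus\{q\}$.

If $\mathcal M$ were compact, this subset would also be closed. Then $X$ would be a compact union of spheres, which is false. So some sequence in $\mathcal M$ converges to a building with at least two components.

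The dual graph of this building is a tree, so it has at least two leaves. Each leaf is a non-constant component of the main level, by the proof of Lemma 3.1. A closed component would have area at least $R$ and leave no area for a second leaf. So there is no closed component, and Lemma 3.1 applies with total weight $2\cdot3-2=4$.

By positivity of intersections, exactly one component $v_0$ meets $L_\infty$. It does so once, at $q$, so it is simple. By (3.2) we have $\operatorname{wt}(v_0)\ge2$, and the other weights add up to at most $2$.

Choose a leaf $v_1\ne v_0$. It is a plane disjoint from $L_\infty$, and its weight is odd and at most $2$. So its weight is one, and $v_1\in\mathcal P$ by Lemma 3.2. ∎

### 3.4 A compact family of planes

**Lemma 3.4.** *The period $T$ of the asymptotic orbit of a plane $u$ in $X$ is at most the area of $u$.*

*Proof.* Let $\rho<0$ be a regular value of $r\circ u$. The form $d\alpha$ is non-negative on $u$ in the ends, so Stokes' theorem gives
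$$
\int u^*\omega\ \ge\ \int_{\{r\circ u\le\rho\}}u^*d(e^r\alpha)\ =\ e^\rho\Big(T+\int_{\{r\circ u\le\rho\}}u^*d\alpha\Big)\ \ge\ e^\rho\, T .
$$
Now let $\rho\to0$. ∎

By Lemma 2.2, the areas of planes in $\mathcal P$ take finitely many values. Let $a$ be the smallest. By Lemmata 3.4 and 2.1(2), the planes in $\mathcal P$ of area $a$ are asymptotic to finitely many orbit families. Among these choose a family $\mathcal O$ whose period $T_{\max}$ is *largest*, and let $Y_j$ be the boundary component that contains it.

Let $\mathcal P_0$ be a connected component of the space of planes in $\mathcal P$ asymptotic to $\mathcal O$. All of these planes have area $a=a_j$.

**Lemma 3.5.** *The space $\mathcal P_0$ is a one-dimensional manifold, and the map $\mathcal P_0\to\mathcal O$ sending a plane to its asymptotic orbit is a local diffeomorphism. Any plane in $\mathcal P_0$ is disjoint from all other sufficiently close planes.*

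*Proof.* Let $u\in\mathcal P_0$. With its orbit free, $u$ has index $1$ and one even puncture, so $c_N=0$. With its orbit fixed, it has index $0$ and no even puncture, so $c_N=-1$. By (D) both problems are regular, and the second has trivial kernel.

Thus the planes near $u$ form a one-dimensional manifold on which the orbit map has non-zero derivative. The orbit of $u$ is simple, so these planes are still embedded. They still miss $L_\infty$, and so they lie in $\mathcal P_0$.

A non-zero tangent vector to this manifold is a normal section $\eta$ along $u$. It has no zeros, because $c_N=0$. It has a non-zero limit at the puncture, because it moves the orbit. So $|\eta|$ is bounded away from zero. The nearby planes are graphs of normal sections $\sigma\eta+o(\sigma)$, with the error uniform in the supremum norm. They are therefore disjoint from $u$ for small $\sigma\ne0$. ∎

**Proposition 3.6.** *The space $\mathcal P_0$ is compact, and hence is a circle.*

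*Proof.* Take a sequence in $\mathcal P_0$ converging to a building. This building has one unmatched negative puncture, asymptotic to an orbit of $\mathcal O$. It has no closed component, since $a<R$. By positivity of intersections, it is disjoint from $L_\infty$. Its weights add up to $1$.

The dual graph is a tree and there is only one unmatched puncture, so some component $v$ has $s(v)=1$. By Lemma 3.1, $v$ is a main level plane of weight one, and all other components have weight zero. In particular, there are no constant components.

By Lemma 3.2 we have $v\in\mathcal P$, so the area of $v$ is at least $a$. This is the whole area of the building. Hence $v$ has area $a$ and is the only component of the main level.

By the choice of $\mathcal O$, the orbit of $v$ has period at most $T_{\max}$. In each lower level, the total period of the positive ends minus that of the negative ends is the integral of $d\alpha$, which is non-negative. The last negative end has period $T_{\max}$. So all these integrals vanish.

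The first lower level, if there is one, thus has zero $d\alpha$-energy and a single positive end at a simple orbit. It is a trivial cylinder, which stability forbids. So the building is the plane $v$ alone. It is asymptotic to $\mathcal O$, and it belongs to $\mathcal P_0$. ∎

### 3.5 Constructing the wall

**Lemma 3.7.** *Distinct planes of $\mathcal P_0$ are disjoint.*

*Proof.* Compactify $X$ by adding $\{-\infty\}\times Y_i$ to each end. Every plane in $\mathcal P_0$ extends to a disc whose boundary lies on the fibre $T_{\mathcal O}\subset Y_j$ swept out by $\mathcal O$.

For $u,u'\in\mathcal P_0$, let $I(u,u')$ be the algebraic intersection number of these discs, after pushing the boundary of $u'$ slightly off $T_{\mathcal O}$ in the direction $\partial_t$. This number is defined for every pair and is invariant under homotopy. So it is constant on $\mathcal P_0\times\mathcal P_0$.

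If $u$ and $u'$ have different orbits, their boundaries are already disjoint. Then $I(u,u')$ is the sum of the positive indices of their actual intersections. Taking $u'$ close to $u$, Lemma 3.5 gives $I=0$. Hence planes with different orbits are disjoint.

Finally, suppose that two distinct planes with the same orbit meet. By (C) the intersection persists when one of them moves slightly in $\mathcal P_0$. By Lemma 3.5 this motion changes its orbit, which is a contradiction. ∎

**Theorem 3.8.** *For every Whitney link $W\subset\mathbb R^4$, some component $W_j$ has a wall, after the neighbourhoods $N_i$ are shrunk. This wall is foliated by symplectic meridian discs.*

*Proof.* The planes in $\mathcal P_0$ are embedded and pairwise disjoint, and their variation in the family is nowhere tangent to them. So they foliate an embedded open solid torus in $X\setminus L_\infty\subset\mathbb R^4$.

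Since $\mathcal P_0$ is compact, the ends of the planes converge uniformly to trivial half-cylinders. For $r_0\ll0$, each plane therefore meets the region $\{r\le r_0\}$ in exactly one half-cylinder. This half-cylinder lies in the end over $Y_j$, is transverse to the level $r=r_0$, and is $C^1$-close to the trivial half-cylinder over its orbit.

Shrink every $N_i$ to the level $r_0$ and remove these half-cylinders from the planes. What remains is a compact solid torus $V$ foliated by symplectic discs. It satisfies conditions (1) and (2) of Definition 2.3.

The embedded torus $\partial V$ lies in a product neighbourhood $T_{\mathcal O}\times(-\delta,\delta)\subset Y_j$. Consider the map $\partial V\to T_{\mathcal O}$ that sends the boundary of each disc to its asymptotic orbit. It is a covering, because $\mathcal P_0\to\mathcal O$ is a covering of circles. The projection of $\partial V$ to $T_{\mathcal O}$ is homotopic to this map, so $\partial V$ is incompressible.

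A closed connected incompressible surface in a product $T^2\times(-\delta,\delta)$ is isotopic to $T^2\times\{0\}$ [Wa, §3]. The isotopy carries the meridian of $V$ to the class $v$ of the orbits in $\mathcal O$, up to sign. By Lemma 2.2 we have $\kappa(v)=\pm1$, which is condition (3). ∎

## 4. Proof of the main theorem

*Proof of Theorem 1.1.* We induct on $m$, the case $m=0$ being empty. By Theorem 3.8 and Lemma 2.4, there are a component $W_j$ and an orientation-preserving embedding $\iota:K\to\mathbb R^4$ such that $\iota(W_0)=W_j$ and $\iota(K)$ misses $W'=W\setminus W_j$.

Since $K$ is star-shaped, the spheres $\iota(sW_0)$ for $0<s\le1$ lie in $\iota(K)$. By isotopy extension, they are the images of $W_j$ under an ambient isotopy that fixes $W'$.

For small $s$, the restriction of $\iota$ to $sK$ is isotopic, within a small ball around $\iota(0)$, to its affine approximation. The group $GL^+(4,\mathbb R)$ is connected. So we may carry $W_j$ to a translate of $s'W_0$ inside an arbitrarily small round ball, while still fixing $W'$.

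The link $W'$ has not moved, so it is still Lagrangian. By induction there is a compactly supported isotopy that puts it in the required form. The complement of $W'$ is connected. We may therefore first move the small ball containing $W_j$, along an arc in this complement, to a position outside the support of that isotopy and away from the balls that it produces. Performing the two isotopies in this order proves the theorem. ∎

*Proof of Corollary 1.2.* The map $(\mu,zw)$ exhibits $\mathbb C^2\setminus W_0$ as a circle bundle over the complement of a round circle in $\mathbb R^3$. This circle passes through the image of the fixed point of the circle action. The bundle has Euler number $\pm1$ on a large sphere, where it is the Hopf fibration. So its fibre is contractible in the total space, and $\pi_1(\mathbb C^2\setminus W_0)\cong\mathbb Z$. Part (1) now follows from Theorem 1.1 and van Kampen's theorem.

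For (2), the Lagrangian projection is a nodal sphere. For (3), the complement of $W_0\#\Sigma$ has the same fundamental group as the complement of $\Sigma$, so (1) applies. ∎

**Remark 4.1.** The characteristic foliation of the wall $V$ is transverse to its symplectic discs, and we have no control over its holonomy. Lemma 2.4 ignores this holonomy, which is why our conclusion is smooth. For tori, [DGI] and [AH] correct the holonomy by inflating along closed curves. To do the same for a nodal sphere, one would need such curves on both sides of the wall, and our construction does not supply them.

## References

[AH] N. Adaloglou and J. Hauber, *Lagrangian tori in the complex projective plane*, arXiv:2612.22754.

[Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. 1 (2007).

[Bo] F. Bourgeois, *A Morse–Bott approach to contact homology*, PhD thesis, Stanford University, 2002.

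[BEHWZ] F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, *Compactness results in symplectic field theory*, Geom. Topol. 7 (2003).

[Co] L. Côté, *On linking of Lagrangian tori in $\mathbb R^4$*, J. Symplectic Geom. 18 (2020).

[DR] G. Dimitroglou Rizell, *The classification of Lagrangians nearby the Whitney immersion*, Geom. Topol. 23 (2019); arXiv:1712.01182.

[DET] G. Dimitroglou Rizell, T. Ekholm and D. Tonkonog, *Refined disk potentials for immersed Lagrangian surfaces*, J. Differential Geom. 121 (2022).

[DGI] G. Dimitroglou Rizell, E. Goodman and A. Ivrii, *Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbb CP^2$*, Geom. Funct. Anal. 26 (2016).

[ES1] T. Ekholm and I. Smith, *Exact Lagrangian immersions with a single double point*, J. Amer. Math. Soc. 29 (2016).

[ES2] T. Ekholm and I. Smith, *Nearby Lagrangian fibers and Whitney sphere links*, Compos. Math. 154 (2018).

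[EP1] Y. Eliashberg and L. Polterovich, *Local Lagrangian 2-knots are trivial*, Ann. of Math. 144 (1996).

[EP2] Y. Eliashberg and L. Polterovich, *The problem of Lagrangian knots in four-manifolds*, in Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

[Ev] J. Evans, *Lectures on Lagrangian torus fibrations*, Cambridge University Press, 2023.

[Ho] H. Hofer, *Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three*, Invent. Math. 114 (1993).

[HLS] H. Hofer, V. Lizan and J.-C. Sikorav, *On genericity for holomorphic curves in four-dimensional almost-complex manifolds*, J. Geom. Anal. 7 (1997).

[Lu] K. M. Luttinger, *Lagrangian tori in $\mathbb R^4$*, J. Differential Geom. 42 (1995).

[McD] D. McDuff, *The local behaviour of holomorphic curves in almost complex 4-manifolds*, J. Differential Geom. 34 (1991).

[MW] M. Micallef and B. White, *The structure of branch points in minimal surfaces and in pseudoholomorphic curves*, Ann. of Math. 141 (1995).

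[Sy] M. Symington, *Four dimensions from two in symplectic topology*, Proc. Sympos. Pure Math. 71 (2003).

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).

[We1] C. Wendl, *Automatic transversality and orbifolds of punctured holomorphic curves in dimension four*, Comment. Math. Helv. 85 (2010).

[We2] C. Wendl, *Lectures on symplectic field theory*, arXiv:1612.01009.
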